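\documentclass[a4paper,12pt]{article}
\usepackage{amsmath,amssymb,amsthm,geometry}
\newtheorem{lemma}{Lemma}[section]
\newtheorem{proposition}[lemma]{Proposition}
\theoremstyle{definition}
\newtheorem{definition}[lemma]{Definition}
\newcommand{\C}{\mathbb C}
\newcommand{\Z}{\mathbb Z}
\newcommand{\A}{\mathbb A}
\newcommand{\g}{\mathfrak g}
\newcommand{\ii}{\mathrm i}
\newcommand{\one}{\mathbf 1}
\newcommand{\id}{\mathrm{id}}
\newcommand{\err}{\operatorname{err}}
\newcommand{\Poly}{\mathrm{Poly}}

\title{Newhouse leaves of codimension zero\\ for polynomials on $\C^n$}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
Among polynomial maps of $\C^2$ of bounded degree, infinitely many sinks are known to persist along leaves of codimension two. We show that the optimal codimension is zero. For all $n\ge2$ and $d\ge2$ there is an open set of polynomial maps of $\C^n$ of degree at most $d$ on which one and the same infinite family of sinks persists. The sinks come from a renormalization fixed point without unstable directions.
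\end{abstract}

\section{Introduction}

An attractor can be observed only if it survives small changes of the system. A single sink always does, but the change it tolerates typically shrinks as its period grows. Newhouse \cite{N} found maps with infinitely many sinks. One may ask in how many directions such a map can be moved while all these sinks are kept.

Benedicks, Martens and Palmisano \cite{BMP} proved that, in unfoldings of certain dissipative homoclinic tangencies, infinitely many sinks can be kept along the leaves of a lamination of codimension two. They did not expect codimension one to occur there. Martens, Palmisano and Tao \cite{MPT} obtained a lamination of codimension two, with holomorphic leaves, in the space $\Poly_d(\C^2)$ of polynomial maps of degree at most $d\ge2$. They suggested that the same is true on $\C^n$.

We show that a leaf can be open. Say that \emph{infinitely many sinks persist} on a set $U$ of maps if there are points $p_1(g),p_2(g),\dots$, holomorphic in $g\in U$, which for every $g\in U$ are attracting periodic points of $g$ with pairwise distinct orbits.

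\paragraph{Theorem A.} For every $n\ge2$ and $d\ge2$, the space $\Poly_d(\C^n)$ contains a nonempty open set on which infinitely many sinks persist.

\medskip
This says more than that each map in the open set has infinitely many sinks: none of the $p_k$ bifurcates anywhere in it. The codimension is optimal. So is the range of $n$ and $d$, since polynomials in one variable and affine maps have finitely many sinks. Other spaces of maps behave in the same way.

\paragraph{Theorem B.} Infinitely many sinks persist on a nonempty open set of holomorphic endomorphisms of $\mathbb P^n$ of degree $d$, for all $n,d\ge2$. The same holds for polynomial automorphisms of $\C^n$ of degree at most $d$, if $n\ge4$ and $d\ge2$, or if $n=3$ and $d\ge4$.

\medskip
Both theorems follow from a statement which allows all holomorphic perturbations.

\paragraph{Theorem C.} For every $n\ge2$ there are a quadratic map of the form
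\begin{equation}\label{quad}
f(x,y)=\big(x^2+c+\beta y,\ y^2+\alpha(x-\zeta)y\big)
\end{equation}
and a polydisc $W\subset\C^n$ with the following property. Infinitely many sinks persist on a ball around $f\times0:(x,y,w)\mapsto(f(x,y),0)$ in the Banach space of bounded holomorphic maps $W\to\C^n$.

\medskip
Holomorphic maps with infinitely many sinks were constructed by Gavosto \cite{Gav}, Buzzard \cite{Bu} and Biebler \cite{Bi}. Buzzard and Biebler obtain residual subsets of open sets, in large degree on $\C^2$ and in low degree on $\C^3$ respectively. Dujardin \cite{Du} shows that such maps accumulate on homoclinic tangencies of dissipative H\'enon maps. In the smooth category, Berger \cite{Be} found locally generic families with infinitely many sinks at every parameter. Recently Berger and Biebler \cite{BB} proved local typicality in the sense of Kolmogorov in class $C^\infty$, and Mints and Turaev \cite{MT} found dense sets of families with infinitely many sinks on an open set of parameters. These last three results concern selected families, whereas here the sinks persist under every small perturbation. In particular, the analogue of Palis' conjecture \cite{Pa} on the density of finitely many attractors fails in $\Poly_d(\C^n)$.

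We do not locate our open sets near a given homoclinic tangency. The method also says nothing about the H\'enon family, because it needs a non-constant Jacobian. So it does not replace the results of \cite{MPT} on unfoldings.

Here is the idea of the proof. We build a finite system of holomorphic maps, a \emph{machine}, which has a sink and can run any given program on a small part of its phase space. We choose a program that reproduces the machine itself. The machine is then a fixed point of a renormalization operator. Each of its pieces is used many times, in such a way that the first order effects of a perturbation cancel. Hence the fixed point has no unstable direction, and every nearby system has a sink at each level of renormalization. A separate argument finds the machine in the iterates of a quadratic map.

Several ideas are borrowed. Suppressing errors by self-simulation is due to G\'acs \cite{Ga}; see also \cite{CG}. The realization of Turing machines by piecewise affine planar maps is Moore's \cite{Mo}, and we use reversible machines in the form of Bennett \cite{Ben}. Cancelling an error by averaging it over frames is the idea of dynamical decoupling in quantum control \cite{VK,KV}. Lemma \ref{approx} is a one-variable Anders\'en--Lempert argument \cite{AL}. Proposition \ref{real} is in the spirit of the universal dynamics of \cite{GTS,Tu}.

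\section{Preliminaries}

We write $z=(x,y)\in\C^2$. A vector field is \emph{split} if it has the form $\xi^1(x)\partial_x+\xi^2(y)\partial_y$. If a local biholomorphism $g$ is perturbed to $g+X$, we call the vector field $\err(g)=Dg^{-1}X$ its \emph{error}. Errors are always computed to first order. With $g^*\xi=Dg^{-1}(\xi\circ g)$ we have
\begin{equation}\label{chain}
\err(g_k\circ\dots\circ g_1)=\sum_j(g_{j-1}\circ\dots\circ g_1)^*\err(g_j).
\end{equation}
Conjugation by $\id+c$ gives $g$ the error $\partial c(g)=c-g^*c$.

Let $N$ be a multiple of $6$, to be fixed below. The \emph{generators} are
$$
I(x)=\ii x,\quad S_p(x)=px,\quad T(x)=x+\tau_1,\quad P(x)=\frac{x}{1-\tau_2x},\quad \Phi(x)=\frac{x}{\sqrt{1+\tau_3x^2}},
$$
where $p$ is a prime factor of $N$. They act on the first coordinate of $\C^2$. The same maps with parameters $\tau_4,\tau_5,\tau_6$, acting on the second coordinate, are generators too. The parameter $\tau$ is close to $\one=(1,\dots,1)$, and equals $\one$ unless it is displayed. The maps $P$ and $\Phi$ are the time one maps of $x^2\partial_x$ and $-\frac12x^3\partial_x$. We regard $P^{\pm1}$ and $\Phi^{\pm1}$ as defined only where the trajectory exists up to time $\pm1$.

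A \emph{word} $g=g^\tau$ is a composition of generators and their inverses. It is a \emph{M\"obius word} if $\Phi$ does not occur. Moving $\tau$ in a direction $m\in\C^6$ gives $g$ an error $\dot g(m)$. For $T,P,\Phi$ this is a multiple of $\partial_x$, $x^2\partial_x$, $x^3\partial_x$ respectively.

A M\"obius map with rational coefficients, having no pole in a closed disc centred on $\mathbb R$, is a word defined on that disc if $N$ is divisible enough. Indeed, it is affine or equal to $A\circ P\circ B$, where $A,B$ are affine and $B$ maps the disc into $\{\operatorname{Re}x<1\}$.

Sets in $\C^2$ are \emph{separated} if, for one of the two coordinates, their real parts lie in pairwise disjoint closed intervals.

\begin{definition}
A \emph{machine} $F$ is a finite directed graph in which each edge $e$ carries a product $B_e$ of two closed analytic Jordan domains, and a word $F_e$ defined on $B_e$. At each vertex the domains $B_e$ of the outgoing edges are separated, and so are the images $F_e(B_e)$ of the incoming edges.
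\end{definition}

For a path $\pi$ we write $F_\pi$ for the composition along $\pi$. A composition \emph{runs} on a compact set if the successive images of the set lie in the interiors of the successive domains. In dimension $n$ we put $F_e(z,w)=(F_e(z),0)$ for $w\in\mathbb D^{n-2}$. Perturbations $F+X$ are given by the Banach space $\mathcal B$ of tuples of bounded holomorphic maps $X_e:\operatorname{int}B_e\times\mathbb D^{n-2}\to\C^n$.

The next two lemmas provide cancellations. Let $\Delta=\{|x|\le10\}$.

\begin{lemma}\label{frames}
For $q\in\{9,11\}$ there are M\"obius maps $\gamma_i$ with rational coefficients and signs $\sigma_i=\pm1$, indexed by $i\in\Z/q$, such that $\sum\sigma_i=1$, the $\gamma_i(\Delta)$ are discs in $\C$ with disjoint real projections, and
$$\sum_{\sigma_i=\sigma}\gamma_i^*\xi=0\qquad\text{for $\sigma=\pm1$ and every affine vector field $\xi$ on $\C$.}$$
\end{lemma}

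\begin{proof}
We need sign classes of sizes $r=4,5,6$, each satisfying $\sum1/\gamma'=0$ and $\sum\gamma/\gamma'=0$. Take the three maps $b_k-c_k/(x-k)$, $k=-1,0,1$, with $(1/c_k)=(1,-2,1)$, and the maps $j-(r-3)x/2$ for $1\le j\le r-3$. The first identity holds. The second holds for suitable rational $b_k$, since the $(x-k)^2$ form a basis of the quadratic polynomials. The $r$ maps are distinct, so they take distinct finite values at some rational point. Precompose them with an affine map sending $\Delta$ to a small disc around that point, and translate the classes apart. This preserves both identities.
\end{proof}

Let $\g\cong\mathfrak{sl}_2\oplus\mathfrak{sl}_2$ be the space of split fields with components of degree at most two. Put $\A=\Z[\ii,1/N]$. The ring $\mathcal R=M_3(\A)\times M_3(\A)$ acts on $\g$ in the monomial basis, and contains the pullbacks by M\"obius words.

\begin{lemma}\label{sums}
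If $N$ is divisible enough, the following holds. Let $K,D$ be closed bidiscs, with $D$ centred at $z_0\in\A^2$, and let $L\in\mathcal R$ and $\varepsilon>0$. There are finitely many M\"obius words $g_i:K\to D$ such that $\sum g_i^*=L$ on $\g$, and
$$\sup_K\Big|\sum g_i^*\rho\Big|\le\varepsilon\sup_D|\rho|$$
for every holomorphic split field $\rho$ on $D$ vanishing to order three at $z_0$.
\end{lemma}

\begin{proof}
Call a M\"obius word \emph{inner} if it maps the closed unit bidisc into itself. The pullbacks by inner words span over $\Z$ a subring $\mathcal T\subset\mathcal R$. The summands of $\g$ are inequivalent absolutely irreducible representations of $\mathrm{PGL}_2\times\mathrm{PGL}_2$. Pairs of rational self-maps of the disc are Zariski dense in this group. By Burnside's theorem, the pullbacks by finitely many such pairs span $M_3(\mathbb Q)^2$. So for suitable $N$ the ring $\mathcal T$ contains $NE_{jl}$ for all matrix units of either block. Pullback by $z\mapsto z/N$ multiplies quadratic terms by $1/N$, and pullback by $I$ multiplies them by $\ii$. Inserting these between $NE_{j3}$ and $NE_{3l}$ gives $\mathcal T=\mathcal R$.

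The pullbacks by the four maps $\pm x^{\pm1}$ sum to zero on $\mathfrak{sl}_2$. Hence so do those by the inner words $\pm(x+2)/16$ and $\pm1/(x+2)$, applied to both coordinates. Let $g_0$ be one of these. Then $-g_0^*g^*$ is a sum of three pullbacks for each inner $g$. So sums of pullbacks by inner words exhaust $g_0^*\mathcal T=\mathcal R$.

Let $A(z)=2^{-k}z$, and let $V\in\mathcal R$ exchange the constant and quadratic coefficients. Then $L=(LV)A^*VA^*$. Write $LV$ and $V$ as fixed sums of pullbacks and expand. If $\rho$ vanishes to order three at $0$, the four factors, from right to left, multiply its norm by at most $4^{-k}$, $C$, $2^k$ and $C$. This proves the lemma for the unit bidisc. For the general case, compose with affine words from $K$ into the unit bidisc and from there into $D$.
\end{proof}

We now fix $N$ so that Lemma \ref{sums} holds and the maps of Lemma \ref{frames} are words on $\Delta$.

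A \emph{tape automaton} has finitely many states and letters. A rule changes the state, and either moves the head by one cell or replaces a given scanned letter $s$ by a letter $s'$. The automaton is \emph{reversible} if each state is left either by one moving rule or by writing rules with distinct $s$, and is entered either by one moving rule or by writing rules with distinct $s'$. The head is at the \emph{left end} when it is on the first cell, and at the \emph{right end} when it is just beyond the last.

\begin{lemma}\label{auto}
Let $\mathcal M$ be a finite set of messages. There is a reversible automaton which has, for each end and each message, an initial state entered by no rule and a final state left by no rule, with the following property.

Let $\mathcal Q$ be a finite set and $\Pi$ a permutation of $\mathcal Q\times\mathcal M$. There are strings $[Q]$, $Q\in\mathcal Q$, of equal length, such that if $\Pi(Q,\mu)=(Q',\mu')$ and $\ell\ge1$, then the automaton started at one end of the tape
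$$\vdash\square^\ell\,[Q]\,\square^\ell\dashv$$
in the initial state $\mu$ stops at the other end in the final state $\mu'$, having replaced $[Q]$ by $[Q']$. It crosses the first block of blanks once, by rules depending only on $\mu$. It then stays on the middle string for a time independent of $\ell$, and crosses the second block once, by rules depending only on $\mu'$. Its last rule at the left end rewrites $\vdash$.
\end{lemma}

\begin{proof}
We may take $\mathcal Q=\{1,\dots,k\}$ with $k\ge2$. The string $[Q]$ has two delimited fields. The first, the register, has $k$ cells, all empty except for a pebble in cell $Q$. The second is a schedule $\#u_1\dots u_r$, independent of $Q$.

The automaton carries $\mu$ to the pebble and writes it in place of the pebble. The register now represents an element of $\mathcal Q\times\mathcal M$. Consider the cyclic shift of the register, and the permutations of the possible contents of its first two cells that preserve the number of nonempty cells. These operations form a finite list independent of $k$, and they generate all permutations of $\mathcal Q\times\mathcal M$. Let $u_1,\dots,u_r$ name operations whose product is $\Pi$. The automaton repeatedly shifts the schedule cyclically by one letter and performs the operation named by its first letter. It leaves this loop when $\#$ is first again. Then it exchanges the message for the pebble and carries the message to the other end.

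All this can be done reversibly. Each operation consists of finitely many sweeps between delimiters, in which a fixed permutation is applied at each cell to the pair formed by the letter and a finite memory. A sweep is a loop entered on reading a delimiter and re-entered only on reading other letters. The main loop is entered when the schedule begins with $\#$ and re-entered only when it does not. The name of an operation is erased from memory by comparing it with the schedule. We use separate states for the two directions of travel.
\end{proof}

Finally, let $\mathcal S$ be the set of compositions of one or more one-variable polynomials of degree exactly two.

\begin{lemma}\label{approx}
Let $D_1,\dots,D_r\subset\C$ be disjoint closed analytic Jordan domains. If $g$ is holomorphic and injective near each $D_i$, then $g$ is a uniform limit on $\bigcup D_i$ of elements of $\mathcal S$.
\end{lemma}

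\begin{proof}
If $\theta(x)=x+cx^j+\dots$ lies in $\mathcal S$ and $\omega^{j-1}=-1$, then $\theta(\omega^{-1}\theta(\omega x))=x+O(x^{j+1})$. So $\mathcal S$ contains such elements with $c\ne0$ and $j$ arbitrarily large. Consider the polynomials $V$ for which there are $\theta_t\in\mathcal S$ with $\theta_t=\id+tV+o(t)$ locally uniformly as $t\downarrow0$. They are closed under addition. By affine conjugation of $\theta$ they include all $b(x-a)^j$. So they include every polynomial.

Suppose that the $g(D_i)$ are disjoint. Join the identity to $g$ by a smooth path of holomorphic injections of a slightly larger union of Jordan domains: shrink the domains, move them, and expand them. By Runge's theorem the velocity field of the path is approximated by polynomial fields, piecewise constant in time. Euler's scheme, with the maps $\theta_t$ as steps, then approximates $g$.

In general, translate the images into the right half-plane and write $g=h^{2^k}$, using different branches of the root $h$ on different $D_i$. Then $h$ has disjoint images.
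\end{proof}

\section{Proof of the Main Results}

The theorems will follow from two propositions.

\begin{proposition}\label{stable}
For every $n\ge2$ there are a machine $F$, a number $\varepsilon_0>0$ and arbitrarily long closed paths with the following property. Along each of these paths, $F+X$ has a periodic point for all $\|X\|<\varepsilon_0$. The point is holomorphic in $X$, and the derivative of the return map has spectral radius in $[\frac14,\frac34]$.
\end{proposition}

\begin{proposition}\label{real}
For every machine $F$ and $\varepsilon>0$ there are a map $f$ of the form \eqref{quad}, affine automorphisms $A_v$ of $\C^2$ and integers $k_e\ge1$ such that, for each edge $e$ from $v$ to $v'$,
$$|A_{v'}^{-1}\circ f^{k_e}\circ A_v-F_e|<\varepsilon\quad\text{on }B_e.$$
\end{proposition}

For the first one we show how programs can correct their own errors, and then build a machine which runs programs.

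\subsection{Programs which correct their errors}

An \emph{instruction} is one of the following maps. It acts on one coordinate, where it has the stated domain; in the other coordinate its domain is $\Delta$.
\begin{itemize}
\item[-] The generators: $I$ on $\Delta$, $S_p$ on $\Delta/p$, $T$ on $\{|x|\le9\}$, and $P,\Phi$ on $\{|x|\le\frac12\}$.
\item[-] The \emph{tests} $q_\pm$, equal to the identity on $\{|x\mp1|\le\frac12\}$.
\item[-] The \emph{rest} $o$, equal to the identity on $\Delta$.
\item[-] A formal inverse of each of these, defined on its image.
\end{itemize}
A \emph{program} is a finite sequence of instructions, written as a composition. An \emph{error model} $\xi$ assigns to each instruction a bounded holomorphic split field on the interior of its domain. By \eqref{chain} each program has an error, which is linear in $\xi$. All estimates below are uniform over $\|\xi\|\le1$.

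A \emph{routine} for a word $g$ on a compact set $K$ is a sequence of programs, indexed by large $\nu$, each of which, in the coordinate $2^\nu z$, runs on $K$ and equals $g^\tau$ for all $\tau$ near $\one$. Errors of routines are written in this coordinate. Bounds on them, such as ``up to $\varepsilon$'', refer to the upper limit as $\nu\to\infty$ of the supremum on $K$. Some terms are unbounded in $\nu$; when we cancel these, we do so exactly.

\begin{lemma}\label{raw}
Let $a$ be a generator other than $\Phi$, or the inverse of one. There is a routine for $a$, on every compact set where $a$ is defined, with error $\eta_a+o(1)$. Here $\eta_a\in\g$ depends only on $\xi$ and $\nu$. The error of a rest has the same form.
\end{lemma}

\begin{proof}
An instruction applied in the chart $x_0+sx$ contributes the field $s^{-1}\xi(x_0+sx)$, which is a quadratic polynomial up to $O(s^2)$. M\"obius pullbacks preserve $\g$. So it suffices to use $o(4^\nu)$ M\"obius instructions, each well inside its domain and with $s=O(2^{-\nu})$.

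For $I$ and $S_p$ use the instruction itself. For $P$ use $P^{2^\nu}$. For $T$, put $t_\nu=2^{-\nu}$ and $t_{j-1}=\frac23(t_j-d_j)$, where $d_j\in\{0,\pm1\}$ is chosen so that $t_{j-1}\in2^{1-j}\Z$. Then $|t_j|\le2$ and $t_0\in\Z$. Multiply by $(2/3)^\nu$ and apply $T^{t_0}$. Then, for $j=1,\dots,\nu$, apply $S_2^{-1}$, $S_3$ and $T^{d_j}$ in this order. The result is the translation by $2^{-\nu}\tau_1$. For inverses, reverse these programs.
\end{proof}

Thus a M\"obius word $g$ has a routine with error $D(g)+o(1)$, where $D(g)\in\g$ is the linear expression in the $\eta_a$ given by \eqref{chain}.

\begin{lemma}\label{measure}
Let $J$ be a routine for the identity on a bidisc centred at $z_0\in\A^2$. Suppose that its error differs by $O(1)$ from its $2$-jet $j\in\g$ at $z_0$. For every $L\in\mathcal R$, compact $K$ and $\varepsilon>0$ there is a routine for the identity on $K$ with error $Lj$ up to $\varepsilon$.
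\end{lemma}

\begin{proof}
We may assume that $K$ is a bidisc centred at $0$. Let $\Sigma$ be the set of expressions $D(h)$, where $h$ is a M\"obius word defined on $K$ that reduces to the empty word by cancelling inverse letters. Then $\Sigma$ is closed under addition.

We claim that $\Sigma$ is a group. By Lemma \ref{sums} there are $g_i:K\to K$ with $\sum g_i^*=-1$. Put $e_0=\sum D(g_i^{-1}g_i)\in\Sigma$. If $e=D(h)\in\Sigma$, the product of the words $g_i^{-1}hg_i$ shows that $e_0-e\in\Sigma$. Taking $e=2e_0$ gives $-e_0\in\Sigma$. Hence $-e\in\Sigma$ for every $e\in\Sigma$.

Now apply Lemma \ref{sums} to $L$ and the bidisc of $J$, obtaining new words $g_i$. The product of the routines $g_i^{-1}Jg_i$ has error $Lj+\sum D(g_i^{-1}g_i)$, up to an arbitrarily small term. The last sum lies in $\Sigma$, so we can cancel it.
\end{proof}

\begin{lemma}\label{clean}
Let finitely many words be given, each defined on a compact set, and let $\varepsilon>0$. There are $c\in\g$ and $m\in\C^6$, depending on $\nu$ and linearly on $\xi$, such that each of these words $g$ has a routine with error $\partial c(g)+\dot g(m)$ up to $\varepsilon$.
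\end{lemma}

We call such routines \emph{clean}.

\begin{proof}
Both $\partial c(g)$ and $\dot g(m)$ obey \eqref{chain}. So it suffices to treat the generators and their inverses.

\emph{M\"obius generators.} The following relations hold for all $\tau$ on a small bidisc:
$$a^{-1}a=\id,\quad I^4=\id,\quad IS_p=S_pI,\quad S_pT=T^pS_p,\quad PS_2=S_2P^2,$$
and generators acting on different coordinates commute. Each relation gives a routine for the identity with error $D(h)+o(1)$. By Lemma \ref{measure}, we may add any $\mathcal R$-linear combination of these $D(h)$ to the error of a routine. So we may compute modulo the linear relations they impose on the $\eta_a$, provided that we divide only by units of $\A$. We treat the $x$-components.

In the monomial basis $I^*=\operatorname{diag}(-\ii,1,\ii)$. The relation $I^4=\id$ shows that $\eta_I$ has no linear term. Since $1\pm\ii$ are units, $\eta_I=\partial c(I)$ for some $c$. Subtract $\partial c(a)$ from every $\eta_a$, so that now $\eta_I=0$. If $a$ commutes with $I$, it follows that $\eta_a=s_ax\partial_x$. If $a$ acts on $y$, then it commutes with $T$ too, so $s_a(x+1)=s_ax$ and $s_a=0$. The relation $S_pT=T^pS_p$ reads
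$$\eta_T(x)+s_{S_p}=\frac1p\sum_{j=0}^{p-1}\eta_T(px+j).$$
For $p=2$, comparing coefficients and dividing by $3$ shows that $\eta_T$ is constant. Then $s_{S_p}=0$ for all $p$. The relation for $P$ is conjugate to that for $T$ and $S_2$ by $x\mapsto-1/x$, so $\eta_P$ is a multiple of $x^2\partial_x$. Thus $\eta_a=\dot a(m)$ for suitable $m_1,m_2$. The relations $a^{-1}a=\id$ give the same for inverses. Note that $c,m_1,m_2$ do not depend on the accuracy or on the compact sets.

\emph{The generator $\Phi$.} Work on a large bidisc, take $k$ large, and put $t=4^{-k}$. The constants in $O(\cdot)$ will not depend on $k$. Clean routines for $I^{\pm1}$, and all applications of Lemma \ref{measure}, are taken with accuracy $8^{-k}$.

Let $Z$ be the program $S_2^{\nu-k}$, and put $U_a=Z^{-1}aZ$. Then $U_I$ is a routine for $I$, and $U_\Phi$ is one for $\Phi_t(x)=x(1+t\tau_3x^2)^{-1/2}$. All $y$-components of the errors below are quadratic, up to the accuracy, so we first discuss $x$-components. An instruction applied at scale $2^{-j}$ contributes a quadratic polynomial, a term $O(4^{-j})x^3$, and $O(8^{-j})$. Summing over $j\ge k$ gives
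$$\err(U_a)=u+v_a+U_a^*u'+b_a\,x^3\partial_x+O(8^{-k}).$$
Here $u,u',v_a$ are the quadratic contributions of $Z$, $Z^{-1}$ and $a$. The coefficients of $v_a$ are $O(2^k)$, $O(1)$, $O(2^{-k})$, and $b_a=O(t)$.

The identity routines $Z^{-1}Z$ and $I^{-1}U_I$ have errors with $2$-jets $j_1,j_2$ satisfying
$$j_1=u+u',\qquad j_2-j_1=(I^*-1)(u'+c)+v_I+O(8^{-k}).$$
Let $L\in\mathcal R$ invert $I^*-1$ on $\partial_x$ and $x^2\partial_x$, and vanish on the other basis vectors. With $v=Lv_I$ and a suitable scalar $s$,
$$L(j_2-j_1)=u'+c-sx\partial_x+v+O(8^{-k}).$$
Precede $U_\Phi$ by an identity routine with error $L(j_2-j_1)-j_1$, and follow it by one with error $-L(j_2-j_1)$. The resulting routine $U$ has error
$$\partial c(\Phi_t)+(\Phi_t^*-1)(sx\partial_x-v)+v_\Phi+b_\Phi x^3\partial_x+O(8^{-k}).$$
We have
$$(\Phi_t^*-1)x\partial_x=tx^3\partial_x,\quad(\Phi_t^*-1)\partial_x=\tfrac32tx^2\partial_x+O(t^2),\quad(\Phi_t^*-1)x^2\partial_x=O(t).$$
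So, now including the $y$-component,
$$\err(U)=\partial c(\Phi_t)+bx^3\partial_x+e+O(8^{-k}),$$
where $b$ is a scalar, $e\in\g$, and the $x$-component of $e$ is bounded as $\nu\to\infty$.

Since $\Phi_tI\Phi_t=I$, the routine $I^{-1}UIU$ is an identity routine. In its error the terms with $c$ and $b$ cancel exactly, leaving $e+\Phi_t^*I^*e+O(8^{-k})$. The $2$-jet of this is $Me+O(8^{-k})$. Here $M$ is triangular, with diagonal $(1-\ii,2,1+\ii)$ in the first block, and $M=2$ in the second. The matrix $M^{-1}$ lies in $\mathcal R$ and is bounded uniformly in $k$. So Lemma \ref{measure} lets us remove $e$ from the error of $U$.

Repeat the corrected routine $4^k$ times. As $x^3\partial_x$ is invariant under $\Phi_t$, we get a routine for $\Phi$ with error $\partial c(\Phi)+4^kb\,x^3\partial_x+O(2^{-k})$. It is clean for a suitable $m_3$. Finally, $\Phi^{-1}=I^{-1}\Phi I$.
\end{proof}

The purpose of $\Phi$ is to make tests harmless.

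\begin{lemma}\label{tests}
Let $K_-,K_+$ be separated compact sets, with $K_-$ on the left, and let $\varepsilon>0$. There are routines for the identity on $K_\pm$, with error at most $\varepsilon$, which agree until one executes $q_+$ and the other $q_-$. There are also such routines which execute $q_\pm^{-1}$ and agree from then on.
\end{lemma}

\begin{proof}
After a dyadic translation, which we include in the word $H$ below, we may assume that $\pm\operatorname{Re}x>0$ on $K_\pm$. The word $H=S_2^j\Phi^{4^j}$ is defined on $K_\pm$, where it equals $\pm(1+4^{-j}x^{-2})^{-1/2}$. So $H\mp1=O(4^{-j})$ and $|H'|\asymp4^{-j}$.

Let $J_\pm=S_2^{-\nu}q_\pm S_2^\nu$. This is a routine for the identity on $\{|x\mp1|\le\frac14\}$ times any disc. Summing Taylor remainders as above, its error is its $2$-jet at $(\pm1,0)$ plus a field $\rho$ with $|\rho|\le C|x\mp1|^3+o(1)$. Run a clean routine for $H$, then $J_\pm$, then a routine cancelling the $2$-jet, and then a clean routine for $H^{-1}$. The error is $H^*\rho=O(16^{-j})$, up to a term which can be made arbitrarily small once $j$ is fixed.

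For the second statement use $q_\pm^{-1}$, and cancel the $2$-jet before $J_\pm$.
\end{proof}

\subsection{A machine which runs programs}

A \emph{flowchart} is a finite directed graph whose arcs are labelled by instructions. Each node has at most one outgoing arc, or exactly two labelled $q_+,q_-$. Each node has at most one incoming arc, or exactly two labelled $q_+^{-1},q_-^{-1}$. In each pair the two tests concern the same coordinate. A node is \emph{quiet} if it is the midpoint of an unbranched chain of $200$ rests. In the next proposition $n=2$.

\begin{proposition}\label{interp}
There are a machine $F$, containing a loop with the map $z\mapsto z/2$ on the closed unit bidisc, and a bounded linear map $X\mapsto\xi(X)$ from $\mathcal B$ to error models, such that the following holds for every flowchart.

For each $\ell\ge1$ and each quiet node $\alpha$ there are a word $H_\alpha$ on $\Delta^2$ and a holomorphic field $b_\alpha$ on $\operatorname{int}\Delta^2$, depending linearly and boundedly on $X$. Suppose that a path between quiet nodes $\alpha,\beta$ spells a program $g$ which runs on a compact set $K$. Then there is a path $\pi$ of $F$ such that:
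\begin{itemize}
\item[(a)] $F_\pi$ runs on $H_\alpha(K)$, and $F^\tau_\pi\circ H^\tau_\alpha=H^\tau_\beta\circ g^\tau$ for $\tau$ near $\one$;
\item[(b)] $H_\alpha^*\err_X(F_\pi)=\err_{\xi(X)}(g)+b_\alpha-g^*b_\beta+o(1)\|X\|$ on $K$, as $\ell\to\infty$.
\end{itemize}
All these paths are closed and end with the same edge $e_0$, and $F_{e_0}=\id$.
\end{proposition}

\begin{proof}
\emph{The machine.} Give each instruction a \emph{name}. Different instructions have different names, except that the two tests $q_\pm$ on one coordinate share a name. A message consists of a phase in $\{1,2,3,4\}$, a direction $\sigma=\pm1$ and, in phases $3$ and $4$, a name. Take the automaton of Lemma \ref{auto} for these messages. Let $(\gamma_i,\sigma_i)_{i\in\Z/9}$ and $(\tilde\gamma_j,\tilde\sigma_j)_{j\in\Z/11}$ be given by Lemma \ref{frames}.

Let $\Omega$ be a closed disc centred at $0$ whose interior contains all $\gamma_i(\Delta)$ and $\tilde\gamma_j(\Delta)$. For each letter $s$ choose a word $h_s(x)=(x+c_s)/\kappa$, with $c_s\in\Z$ and $\kappa$ a fixed power of $2$, so that the discs $h_s(\Omega)\subset\operatorname{int}\Omega$ have disjoint real projections. A tape $s_1\dots s_k$ with $p$ cells to the left of the head, together with \emph{indices} $i,j$ and \emph{data} $(x,y)\in\Delta^2$, is represented by the point
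$$\big(h_{s_p}\cdots h_{s_1}\gamma_i(x),\ h_{s_{p+1}}\cdots h_{s_k}\tilde\gamma_j(y)\big).$$

The vertices of $F$ are the states of the automaton, together with one isolated vertex carrying the loop. A move to the right gives, for every letter $s$, an edge with map $h_s\times h_s^{-1}$ on $\Omega\times h_s(\Omega)$. A move to the left gives the inverses of these maps. A writing rule gives the map $\id\times h_{s'}h_s^{-1}$ on $\Omega\times h_s(\Omega)$.

The remaining edges, called \emph{visits}, lead from final states to initial states at the same end. At the left end they act on $x$, have domain $\Omega$ in $y$, and are defined for each $i$ as follows.
\begin{itemize}
\item[-] In phase $1$, apply $\gamma_{i+1}\gamma_i^{-1}$ on $\gamma_i(\Delta)$ and multiply $\sigma$ by $\sigma_i\sigma_{i+1}$.
\item[-] In phase $3$, let $a$ be an instruction on $x$ with the name in the message, and let $\Delta_a$ be its domain in $x$. Apply $\gamma_ia\gamma_i^{-1}$ on $\gamma_i(\Delta_a)$, and replace the name by that of $a^{-1}$. If the name concerns $y$, apply the identity on $\gamma_i(\Delta)$ and keep the message.
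\end{itemize}
Visits at the right end are defined in the same way in phases $2$ and $4$, using $y$, $\tilde\gamma_j$ and $\tilde\sigma_j$. Reversibility and Lemma \ref{frames} show that domains and images are separated as required. Note that $F$ does not depend on any flowchart.

\emph{The orbit.} Group the arcs of the flowchart into \emph{gates}: pairs with a common origin, pairs with a common end, and the remaining single arcs. When an arc labelled $a$ is traversed backwards, read its label as $a^{-1}$. A node $\alpha$ and a direction $\sigma$ determine at most one gate $\Gamma$ and one name $\lambda$, and $(\Gamma,\sigma,\lambda)$ determines $\alpha$. Let $\mathcal Q$ be the set of nodes and gates. Let $\Pi$ be a permutation extending the rules
\begin{align*}
(\alpha;1,\sigma)&\mapsto(\alpha;2,\sigma),&(\alpha;2,\sigma)&\mapsto(\Gamma;3,\sigma,\lambda),\\
(\Gamma;3,\sigma,\lambda)&\mapsto(\Gamma;4,\sigma,\lambda),&(\Gamma;4,\sigma,\lambda)&\mapsto(\alpha';1,\sigma),
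\end{align*}
where $\alpha'$ is the node determined by $(\Gamma,-\sigma,\lambda)$. These rules are injective, so $\Pi$ exists. We use the tapes which Lemma \ref{auto} gives for $\Pi$.

A \emph{round} consists of four visits, each followed by a crossing of the tape. It starts at the left end, with a node on the tape, in the final state of phase $1$ and direction $\sigma=\sigma_i\tilde\sigma_j$. The relation $\sigma=\sigma_i\tilde\sigma_j$ is preserved throughout. The round increases $i$ and $j$ by one. It then follows one arc in the new direction $\sigma$, and applies its instruction to the data. Let $H_\alpha$ send the data to the starting point of a round with node $\alpha$ and $i=j=0$.

Number the nodes of the given path by $t=0,\dots,L$, and continue the numbering along the rests at both ends. After $r$ rounds, the state $(t,0,0)$ has become $(t+t_r,r,r)$, where $t_r=\sum_{k=1}^r\sigma_k\tilde\sigma_k$. As $9$ and $11$ are coprime,
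$$t_{99}=\Big(\sum\sigma_i\Big)\Big(\sum\tilde\sigma_j\Big)=1,\qquad |t_r|\le50\quad(0\le r\le99).$$
So $99L$ rounds lead from $(0,0,0)$ to $(L,0,0)$. They define $\pi$. Statement (a) holds for all $\tau$ near $\one$, since the words $h_s$, $\gamma_i$, $\tilde\gamma_j$ and the backward steps cancel formally.

\emph{The error.} Let $E(t,i,j)$ be the error of the round starting from $(t,i,j)$, pulled back to the initial data in $K$. The left side of (b) equals
$$\sum_{r=0}^{98}\ \sum_{t=t_r}^{L-1+t_r}E(t,r,r)=\sum_{t=0}^{L-1}\sum_{i,j}E(t,i,j)+b_\alpha-g^*b_\beta .$$
Here $b_\alpha=-\sum_r\sum_{t=0}^{t_r-1}E(t,r,r)$, with the usual sign convention if $t_r<0$. This field involves only the rests around $\alpha$, so it does not depend on the path. The same holds at $\beta$.

Fix $t$, and consider the $x$-component of $\sum_{i,j}E(t,i,j)$ in the current data coordinates. Fix one of the crossings, or one of the visits at the right end. The current indices range over all pairs $(i,j)$. Group them by $j$ and $\sigma$. In one group, $i$ runs through a full sign class, while the data, the tape, the message and the edges used are the same. At each of these edges the point is $(A\gamma_i(x),y')$. Here $y'$ does not depend on $i$, and $A$ is the composition of the $p$ maps $h_s$ to the left of the head. All our maps are products, so this edge contributes
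$$\sum_i\gamma_i^*A^*\chi(\cdot,y'),$$
where $\chi$ is the $x$-component of its error. By Lemma \ref{frames} the affine part of $A^*\chi(\cdot,y')$ cancels. By Cauchy's estimate the remainder is $O(\kappa^{-p})\|X\|$.

The edges with $p>\ell/2$ therefore contribute $O(\ell\kappa^{-\ell/2})\|X\|$. The others are used in crossing the left block of blanks. There the edge and $A$ depend only on the message and on $p$. Moreover, $y'$ is within $O(\kappa^{-\ell/2})$ of the fixed point $y_*$ of $h_\square$, or of $h_\vdash(y_*)$. The same holds for $y'$ during the visits at the left end, where $A=\id$. So, as $\ell\to\infty$, the $x$-component converges to a field which depends on $x$ alone, is bounded by a constant times $\|X\|$, and is determined by $X$ and the messages. The $y$-component is treated symmetrically.

The messages without names are the same for all $t$. The others are determined by $\sigma$ and the instruction executed. Let $a_t$ label the arc from $t-1$ to $t$. In the data coordinates at the node $t$ we obtain
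$$\sum_{i,j}E(t,i,j)=\chi_0+\chi^+(a_{t+1})+\chi^-(a_t^{-1})+o(1)\|X\|,$$
where the split fields on the right depend only on $X$ and the instruction shown. Define
$$\xi(X)_a=\chi_0+\chi^+(a)+a^*\chi^-(a^{-1}).$$
Summing over $t$ gives $\err_{\xi(X)}(g)$ plus $\chi^-(o^{-1})-g^*\chi^-(o^{-1})$. We absorb this last term in $b_\alpha$ and $b_\beta$.
\end{proof}

\subsection{Renormalization}

\begin{proof}[Proof of Proposition \ref{stable}]
Let $F$ be the machine of Proposition \ref{interp}, and let $\varepsilon>0$ be small. We first take $n=2$, and build a flowchart which imitates $F$.

For each vertex $v$ take a quiet node $\alpha_v$. After the $100$ rests that follow it, add a routine cancelling their error, by Lemmas \ref{raw} and \ref{measure}. Next, split off the domains $B_e$ of the outgoing edges one at a time, using Lemma \ref{tests}. On the branch of $e$ place a clean routine for $F_e$, with the same $c,m$ for all $e$. Join the branches of the edges ending at $v'$ one at a time, using the second part of Lemma \ref{tests}. Finish with a routine cancelling the error of the $100$ rests that precede $\alpha_{v'}$. Splitting and joining are possible because the domains and the images are separated.

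Fix a large $\nu$ and put $\delta=2^{-\nu}$. For each edge $e$ from $v$ to $v'$ we now have a path from $\alpha_v$ to $\alpha_{v'}$. In the coordinate $z/\delta$ its program runs on $B_e$, equals $F_e^\tau$, and has error
$$\partial c(F_e)+\dot F_e(m)+O(\varepsilon)\|\xi\|,$$
with a constant depending only on $F$. Take $\xi=\xi(X)$, so that $c$ and $m$ are bounded linear functions of $X$. Now fix $\ell$ large, and let $\pi(e)$ be the path given by Proposition \ref{interp}. Define
\begin{align*}
\Psi_v(z)&=H^\tau_{\alpha_v}\big(\delta z-\delta c(z)-b_{\alpha_v}(\delta z)\big),\\
R(\tau,X)_e&=\Psi_{v'}^{-1}\circ(F^\tau+X)_{\pi(e)}\circ\Psi_v .
\end{align*}
The unperturbed orbits of the $B_e$ stay in compact subsets of the interiors of the domains. So $R$ is a holomorphic map from a neighbourhood of $(\one,0)$ to $\mathcal B$. By (a) we have $R(\tau,0)=F^\tau$. The charts $\Psi_v$ remove the terms with $c$ and $b$ in (b). Hence, for $\varepsilon$ small and $\ell$ large,
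\begin{equation}\label{deriv}
\big\|D_XR(\one,0)X-D_\tau F^\tau|_{\tau=\one}\,m(X)\big\|\le\tfrac14\|X\|.
\end{equation}

For $n>2$ write $X=(X^z,X^w)$, and apply the above to $X^z(z,0)$. Extend the charts by
$$\Psi_v(z,w)=\big(\Psi_v(z),\ \eta w+X^w_{e_0}(H_{\alpha_v}(\delta z),0)\big).$$
The unperturbed machine forgets $w$ after one step. So, to first order, the $w$-component of the output is the one created by the last edge $e_0$, and the chart at $v'$ removes it. The $z$-component differs from the planar one only through the first edge, by $O(\eta)\|X\|$. Thus \eqref{deriv} holds with $\frac13$ in place of $\frac14$ if $\eta>0$ is small.

Put $\tau'=\tau+m(X)$ and $X'=R(\tau,X)-F^{\tau'}$. Since $R(\tau,0)=F^\tau$, we get
$$\|X'\|\le\big(\tfrac13+C|\tau-\one|+C\|X\|\big)\|X\|\le\tfrac12\|X\|,\qquad|\tau'-\tau|\le C\|X\|$$
near $(\one,0)$. So for $\|X\|<\varepsilon_0$, with $\varepsilon_0$ small, we can iterate indefinitely starting from $(\one,X)$. We obtain systems $F^{\tau_k}+X_k$, holomorphic in $X$, with $\|X_k\|\le2^{-k}\varepsilon_0$.

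On the loop, the $k$-th system is a small perturbation of $(z,w)\mapsto(z/2,0)$. It has a fixed point, holomorphic in $X$, with spectral radius in $[\frac14,\frac34]$. The charts carry a periodic point of each system to a periodic point of the preceding one, with conjugate return map, each edge $e$ being replaced by $\pi(e)$. After $k$ such steps we obtain the required periodic point of $F+X$, along a path of length at least $2^k$ which does not depend on $X$.
\end{proof}

\subsection{Quadratic maps}

Let $\mathcal U$ be the set of locally uniform limits of maps $A^{-1}\circ f^k\circ A$, with $f$ as in \eqref{quad}, $k\ge1$ and $A$ an affine automorphism. This set is closed under limits and affine conjugacy.

\begin{lemma}\label{first}
If $C,E\in\C$ and $g\in\mathcal S$ fixes $0$, then $\mathcal U$ contains
$$(u,v)\mapsto\big(u^2+C+Euv,\ g(uv)\big).$$
\end{lemma}

\begin{proof}
By approximation we may assume that $g=\kappa\,Q_{a_k}\circ\dots\circ Q_{a_1}$, where $Q_a(v)=v+av^2$ and $\kappa,a_i\ne0$.

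\emph{A periodic orbit.} Let $\rho_\pm(x)=\pm\sqrt{x-c}$ be the inverse branches of $x^2+c$. For $c=-2$ they attract to $2$ and $-1$. Fix a large $J$. We look for a real $c$ and a cycle $x_0,\dots,x_M=x_0$ of $x^2+c$, with $x_J=0$, such that the signs of the points following $0$ are
$$-,\ +^{m_0},\ \big(-^{m'_1},+,-,-,+^{m_1}\big),\ \dots,\ \big(-^{m'_{k-1}},+,-,-,+^{m_{k-1}}\big),\ -^{m'_k},\ -^J .$$
Exponents denote repetition. Pull $0$ back along this list to define $x_{J+2}(c)$. If $m_0$ is large compared with the lengths in brackets, the intermediate value theorem gives a solution of $x_{J+2}(c)=c^2+c$ with $0<c+2=O(3^{-m_0})$.

We let first $m_0$ and $m'_k$ tend to infinity, with $m'_k=O(m_0)$, then the lengths in brackets, and last $J$. Estimates refer to these successive limits. In the limit, the orbit spends each run $+^{m_i}$ near $2$ and leaves through the points $\rho_+^r(-1)$. It spends each run $-^{m'_i}$ near $-1$ and leaves through the points $\rho_-^r(\sqrt2),\sqrt2,0,-2$, or through the points $\rho_-^r(0)$ if $i=k$. The distance to the fixed point decays exponentially in the time remaining in a run. Let $j_i$ be the first time of the run $-^{m'_i}$. Call these times \emph{special}.

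\emph{Scales.} In \eqref{quad} take $\zeta=x_0$, and put $\lambda_j=\alpha(x_j-x_0)$. The limit of $x_0$ is $\zeta_J=\rho_-^J(0)$, computed at $c=-2$. No other limit point listed above equals $\zeta_J$. So for fixed $J$ the $\lambda_j$ with $0<j<M$ stay away from $0$. Their limiting values at the fixed points are
$$\lambda_+=\alpha(2-\zeta_J),\qquad\lambda_-=\alpha(-1-\zeta_J),$$
and $\lambda_-\to0$ as $J\to\infty$. Define nonzero numbers $s_j,r_j$, for $0\le j\le M$, by
\begin{align*}
s_{j+1}&=2x_js_j\ \ (j\ne J),&s_{J+1}&=s_J^2,&s_M&=s_0,\\
r_{j+1}&=\lambda_jr_j\ \ (j\ne0),&r_1&=\alpha s_0r_0,&r_{j_1}&=a_1\lambda_{j_1}.
\end{align*}
Then $|s_J|\asymp4^{-m_0}2^{-m'_k}$, and
$$\frac{r_{j_{i+1}}}{r_{j_i}}\sim C_1\lambda_+^{m_i}\lambda_-^{m'_i},\qquad\frac{r_M}{r_0}\sim C_2\Big(\frac{\lambda_+}4\Big)^{m_0}\Big(-\frac{\lambda_-}2\Big)^{m'_k}.$$
The constants $C_1,C_2$ are nonzero and do not depend on the lengths that tend to infinity in the respective formula.

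Fix $\alpha$ with $|\alpha|>100$ so that, for all large $J$, each of the pairs $(\lambda_+,\lambda_-)$ and $(\lambda_+/4,-\lambda_-/2)$ generates a dense subgroup of $\C^*$. Almost every $\alpha$ will do: a nontrivial character vanishing on a pair imposes one of countably many nontrivial real-analytic equations on $(\log|\alpha|,\arg\alpha)$. In each pair one modulus is greater than $1$ and the other is less. So products with large positive exponents are dense too. We can therefore choose the lengths so that
$$r_{j_i}/\lambda_{j_i}\to a_i,\qquad r_M/r_0\to\kappa .$$
The second condition gives $m'_k=O(m_0)$ and, as $|\lambda_+/4|\ge16$, also $4^{m_0}=O(|2/\lambda_-|^{m'_k/2})$. Hence
\begin{equation}\label{small}
|r_0/s_0|\asymp|\lambda_-|^{m'_k}4^{m_0}2^{m'_k}=O\big(|8\lambda_-|^{m'_k/2}\big)\to0 .
\end{equation}

\emph{The return map.} Replace $c$ by $c+\frac32Cs_{J+1}$ in \eqref{quad}. At time $j$ use the coordinates $x=x_j+s_ju$, $y=r_jv$, and put $\omega_j=r_j/s_{j+1}$. The $j$-th step of $f$ is
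\begin{align*}
u'&=u+\frac{s_j}{2x_j}u^2+\frac32C\frac{s_{J+1}}{s_{j+1}}+\beta\omega_jv&&(j\ne J),\\
u'&=u^2+\frac32C+\beta\omega_Jv&&(j=J),\\
v'&=v\Big(1+\frac{r_j}{\lambda_j}v+\frac{\alpha s_j}{\lambda_j}u\Big)&&(j\ne0),\\
v'&=v\Big(u+\frac{r_0}{\alpha s_0}v\Big)&&(j=0).
\end{align*}
In the first limit $s_j=O(4^{-m_0})$ and $M=O(m_0)$. So the coefficients $s_j/x_j$ and $s_j/\lambda_j$ have total modulus tending to $0$. The sum of the $s_{J+1}/s_{j+1}$ converges absolutely to $1-\frac14-\frac1{16}-\dots=\frac23$, the terms with $j<J$ being negligible. By \eqref{small}, step $0$ tends to $v'=uv$.

It remains to estimate $r_j/\lambda_j$ and $\omega_j$. Away from the times $0$ and $J-1$ we have $\omega_{j+1}/\omega_j=\lambda_j/2x_{j+1}$. Along a run $+^{m_i}$, and during the two steps before it, $|\lambda_j|\ge90$, so $|r_j|$ and $|\omega_j|$ grow by a factor at least $20$ at each step. Along a run $-^{m'_i}$ we have $\frac12\le|\lambda_j/\lambda_-|\le2$, so they decay by a factor $O(\lambda_-)$ at each step. The exception is a final stretch, of length depending only on $J$, by which time the terms are negligible. Since $r_{j_i}=O(\lambda_-)$, it follows that
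$$\sum_{j\ne0\text{ not special}}|r_j/\lambda_j|=O(\lambda_-).$$

Put $\Theta=\sum_{J<j\le j_1}\omega_j$. By geometric growth, $|\Theta|\ge\frac12\sum_{J<j\le j_1}|\omega_j|$. The other $\omega_j$ have total modulus $O(\lambda_-)|\Theta|$. Indeed, those with $j\le J$ are $O(\omega_{J+1})=o(\Theta)$, and those just after $j_1$ decay by factors $O(\lambda_-)$. The later ones are negligible, because the orbit passes at distance of order $2^{-m_i}$ from $0$ before the run $+^{m_i}$, so that
$$|\omega_{j_{i+1}}/\omega_{j_i}|\asymp|s_{j_i}/s_{j_{i+1}}|\asymp2^{-m_i-m'_i}\to0 .$$

Choose $\beta=E/\Theta$. Up to terms whose coefficients have total modulus $O(\lambda_-)$, the recursion now does the following. It replaces $v$ by $uv$, squares $u$, adds $C+Euv$ to the square, and applies $Q_{a_1},\dots,Q_{a_k}$ to the second coordinate. By the discrete Gronwall inequality, $f^M$ in the coordinates at time $0$ is the asserted map up to $O(\lambda_-)$, on any given compact set. Let $J\to\infty$.
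\end{proof}

\begin{lemma}\label{second}
For $b\in\C$ and $g\in\mathcal S$, the map $G(x,y)=(g(y),x+by)$ lies in $\mathcal U$.
\end{lemma}

\begin{proof}
Let $a\ne0$, $u_0=a/2$ and $h=-g/a$. Define
$$g_\delta(t)=1+\frac\delta{u_0}\,h\Big(\frac{t-u_0}\delta\Big),\qquad\theta(v)=v-\frac{g_\delta(0)}{(g_\delta(0)-1)^2}(v-1)^2 .$$
As $\delta\to0$ we have $g_\delta(0)\to\infty$. So $\theta\circ g_\delta\in\mathcal S$ fixes $0$, and equals $g_\delta+o(\delta^2)$ for $t=u_0+O(\delta)$. Apply Lemma \ref{first} to this polynomial, with $C=u_0-u_0^2-Eu_0$. In the coordinates $u=u_0+\delta x$, $v=1+\delta y/u_0$ the resulting map tends to
$$(x,y)\mapsto\big(ax+E(x+y),\ h(x+y)\big).$$
In the coordinates $X=-ay$, $Y=x+y$ this is $(X,Y)\mapsto(g(Y),\,X+(a+E)Y-g(Y)/a)$. Take $E=b-a$ and let $a\to\infty$.
\end{proof}

\begin{proof}[Proof of Proposition \ref{real}]
It suffices to prove the statement with a map $G$ of Lemma \ref{second} in place of $f$. By Lemma \ref{approx} we may prescribe $g$ on finitely many disjoint Jordan domains, provided that it is injective on each.

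Fix a small $b\ne0$. To a pair of \emph{addresses} $p,p'\in\C$ attach the chart $(x,y)=(p'-bp+s,\ p+t)$. If
$$g(p+t)=p''-bp'+\psi(t),$$
then $G$ maps the chart $(p,p')$ to the chart $(p',p'')$ by $(s,t)\mapsto(\psi(t),s+bt)$.

Give each vertex $v$ a pair $(p_0^v,p_1^v)$. Let $A_v$ be its chart, with the coordinates exchanged if necessary so that $t$ separates the outgoing domains. Give each edge $e$ from $v$ to $v'$ the sequence
$$p_0^v,\quad p_1^v,\quad p_2^e,\quad p_3^e=bp_2^e,\quad(p_4^e),\quad p_0^{v'},\quad p_1^{v'}.$$
The term $p_4^e$ is included when a fifth step is needed to put the coordinates in the right order at $v'$. Choose all addresses far apart compared with the sizes of the $B_e$ and their images.

Define $g$ by the displayed formula along these sequences. Near $p_0^v$ take $\psi=\id$ on a small neighbourhood of the projection of $B_e$. These neighbourhoods are disjoint for different $e$. Near $p_1^v$ take $\psi=\id$ on a large disc. There $g$ does not depend on $e$, because $p_3^e-bp_2^e=0$. Near $p_2^e$ and $p_3^e$ let $\psi$ be the two components of $F_e$, and near $p_4^e$ let $\psi=\id$. The four or five steps compose to $F_e+O(b)$ on $B_e$.
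\end{proof}

\subsection{The theorems}

\begin{proof}[Proof of Theorem C]
Take $F$ and $\varepsilon_0$ from Proposition \ref{stable}. Apply Proposition \ref{real} with $\varepsilon$ much smaller than $\varepsilon_0$, and extend the $A_v$ by the identity in $w$. Let $W$ be a large polydisc. For $g$ in a small ball around $f\times0$, the maps $A_{v'}^{-1}g^{k_e}A_v$ form a system $F+X(g)$, where $X(g)$ is holomorphic in $g$ and $\|X(g)\|<\varepsilon_0$.

We obtain attracting periodic points $p_k(g)$, holomorphic in $g$, and return times tending to infinity, over which the derivative has spectral radius at least $\frac14$. For a fixed sink, the spectral radius over time $t$ tends to $0$ as $t\to\infty$. So at the centre of the ball each orbit occurs for only finitely many $k$. Pass to a subsequence whose orbits are distinct there.

For given $j,k,l$, the set of $g$ with $p_k(g)=g^j(p_l(g))$ is closed. It is also open, since a sink has a unique continuation. As the ball is connected, the orbits are distinct for every $g$ in it.
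\end{proof}

\begin{proof}[Proof of Theorems A and B]
The ball of Theorem C meets $\Poly_d(\C^n)$ in an open set which contains $f\times0$. This proves Theorem A.

Homogenize $f\times0$ in degree $d$. Nearby tuples of forms of degree $d$ define holomorphic maps on $W$ close to $f\times0$. Those without a common zero are open and dense among them, and define endomorphisms of $\mathbb P^n$.

For $n\ge4$, the quadratic automorphisms
$$(z,w,w')\mapsto(f(z)+tw,\ tz,\ tw'),\qquad z,w\in\C^2,\quad w'\in\C^{n-4},\quad t\ne0,$$
tend to $f\times0$ as $t\to0$. For $n=3$ we may assume that $\beta\ne0$. The automorphism $(x,y)\mapsto(x,x^2+c+\beta y)$ conjugates $f$ to a map $(u,v)\mapsto(v,h(u,v))$ with $\deg h\le4$. The product of this map with $0$ is the limit of the automorphisms $(u,v,w)\mapsto(v,\,h(u,v)+tw,\,tu)$. In each case Theorem C applies to a neighbourhood of one of these automorphisms.
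\end{proof}

\end{document}
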